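\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\s}{\mathfrak s}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\widetilde}

\title[The invariant $\beta$ and rational balls]{Manolescu's invariant of the
boundary of a rational ball without $4$-torsion is at most one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Manolescu showed that his invariant $\beta(Y)$ of a homology $3$-sphere
vanishes when $Y$ bounds a smooth spin rational homology ball $W$. An example
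of Fintushel and Stern shows that the spin condition cannot be dropped. We
obtain two results for balls which need not be spin, assuming that $H_1(W;\Z)$
has no element of order $4$. The first is that the relative mod $2$
Seiberg--Witten numbers of $W$ in positive dimension do not change when the
spin$^c$ structure is twisted by a real line bundle. The second is the sharp
bound $|\beta(Y)|\le 1$, valid for any number of $\Z_2$ summands in
$H_1(W;\Z)$. In particular a Seifert homology sphere which bounds such a ball
has Neumann--Siebenmann invariant $|\bar\mu|\le1$.
\end{abstract}

\maketitle

\section*{Introduction}

Manolescu's invariant $\beta(Y)\in\Z$ of an oriented integral homology
$3$-sphere $Y$ is read off from the $\mathrm{Pin}(2)$-equivariant cohomology of
the Seiberg--Witten Floer space of $Y$. It reduces modulo $2$ to the Rokhlin
invariant and satisfies $\beta(-Y)=-\beta(Y)$. For a Seifert homology sphere,
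Stoffregen \cite{StSeifert} identified $-\beta$ with the Neumann--Siebenmann
invariant $\bar\mu$ of \cite{Neumann}.

If $Y$ bounds a smooth negative definite spin $4$-manifold $W$, then by
Manolescu \cite{Man16}
$$\beta(Y)\ \ge\ \tfrac18\, b_2(W).$$
Hence $\beta$ vanishes on the boundary of a spin rational homology ball.
Non-spin rational balls behave differently. Fintushel and Stern \cite{FS} found
one bounded by the Brieskorn sphere $\Sigma(2,3,7)$, which has $\beta=-1$, and
Akbulut and Larson \cite{AL} found infinitely many Brieskorn spheres of Rokhlin
invariant one which bound rational balls. This raises the question of which
values $\beta$ and $\bar\mu$ can take on the boundary of a rational ball.

Here we answer the question for all rational balls whose first homology has no
element of order $4$. In Theorem \ref{twist} we compare the relative
Seiberg--Witten numbers of spin$^c$ structures which differ by a real line
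bundle. From this comparison we obtain the following theorem, in which $h(W)$
is the number of cyclic summands of order at least $4$ in the $2$-primary part
of $H_1(W;\Z)$.

\medskip\noindent
\textbf{Theorem \ref{main}.}
\emph{Let $W$ be a smooth negative definite $4$-manifold with $b_1(W)=0$,
bounded by an integral homology sphere $Y$. If $w_2(W)$ is the square of a
class in $H^1(W;\Z_2)$, then}
$$\beta(Y)\ \ge\ \tfrac18\, b_2(W)-1-\lfloor h(W)/2\rfloor .$$
\emph{In particular, if $W$ is a rational homology ball and $H_1(W;\Z)$ has no
element of order $4$, then $\beta(Y)\in\{-1,0,1\}$.}
\medskip

All three values occur. We do not settle the question for arbitrary rational
balls: when there are elements of order $4$ the condition on $w_2$ is a real
restriction, and our bound grows with $h(W)$.

The usual way to study a non-spin manifold with even intersection form is to
pass to a spin cover. Bohr \cite{Bohr} and Lee and Li \cite{LL} did this for
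closed manifolds, in their work on the conjecture $b_2\ge\frac54|\sigma|$. The
resulting bounds get weaker as the number of $2$-torsion summands of $H_1$
grows, because the spin cover can have a large first Betti number. We never use
the spin cover. We join a spin$^c$ structure to its conjugate by a sequence of
twists, each belonging to a double cover with small first Betti number. A
lemma on cup products modulo $2$ shows that there are enough such covers. Each
twist preserves the relevant Seiberg--Witten numbers exactly, so the length of
the sequence plays no part.

The comparison for a single double cover is a localization argument. For
closed manifolds, arguments of this kind are due to Ruan and Wang \cite{RW},
Nakamura \cite{Nakamura}, Szymik \cite{Szymik} and Baraglia \cite{Baraglia}. In
our setting the cover has boundary $Y\sqcup Y$, and we evaluate its relative
Bauer--Furuta map on the external Steenrod square of a Floer cohomology class.

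\section{The Floer model for a double cover}

All $4$-manifolds are smooth, compact, connected and oriented. Cohomology has
coefficients in $\F=\Z_2$ unless others are shown. We write $T=S^1$ and
$G=\mathrm{Pin}(2)=T\cup jT$, so that
$$H^*(BT)=\F[x],\qquad H^*(BG)=\F[q,v]/(q^3),$$
with $x,q,v$ of degrees $2,1,4$. The class $v$ restricts to $x^2$. The
one-point compactification of a representation $R$ is $R^+$. The group $T$ acts
trivially on $\R$ and with weight one on $\C$, and $\wt\R$ is the sign
representation of $G/T$.

\subsection{The Floer space and the invariant $\beta$}

\begin{definition}[Manolescu \cite{Man16}]\label{swf}
A \textbf{space of type SWF at level $s$} is a finite pointed $G$-CW complex
$I$ such that $I^T$ is $G$-homotopy equivalent to $(\wt\R^s)^+$ and $G$ acts
freely on $I\setminus I^T$.
\end{definition}

The Borel cohomology $\wt H^*_G(I^T)$ is a free $H^*(BG)$-module on a Thom
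class $\theta$ of degree $s$. Restriction $\wt H^*_G(I)\to\wt H^*_G(I^T)$
becomes an isomorphism when $v$ is inverted. Let $p(I)$ be the least $p\ge0$
for which $qv^p\theta$ lies in the image of restriction.

Let $Y$ be an integral homology sphere with a metric. Let $V$ be the Coulomb
slice of its Seiberg--Witten configuration space, and let $V^\mu_\lambda$ be
the sum of the eigenspaces of the linearized flow with eigenvalues in
$(\lambda,\mu]$. For large $\nu$, the Conley index $I$ of the approximate
Seiberg--Witten flow on $V^\nu_{-\nu}$ is a space of type SWF at level $s$,
where
$$V^0_{-\nu}\cong\wt\R^s\oplus\mathbb H^t .$$
Put $n=\operatorname{ind}_\C D+\frac18(\sigma(W)-c_1(\s)^2)$, where $(W,\s)$ is
any spin$^c$ manifold bounded by $Y$ and $D$ is its Dirac operator with the
spectral boundary condition. This integer depends only on $Y$ and its metric.

\begin{definition}[Manolescu \cite{Man16}]\label{beta}
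The invariant $\beta$ is given by $\beta(Y)=2p(I)-2t-n$.
\end{definition}

In the notation of \cite{Man16} one has $b(I)=s+4p(I)$.

\subsection{The relative Bauer--Furuta map}\label{BFsec}

\begin{definition}\label{local}
Let $m\ge0$. A \textbf{local map of weight $m$} is a pointed $T$-map
$$f\colon(\R^s\oplus\C^m\oplus E)^+\longrightarrow E^+\wedge I,
\qquad E=\R^a\oplus\C^c,$$
which is a homotopy equivalence on $T$-fixed sets. Two local maps are
\textbf{stably equivalent} if they become $T$-homotopic after suspension and a
$T$-linear change of coordinates. The \textbf{conjugate} of $f$ is
$\bar f=(\iota\wedge j)\circ f\circ\iota$, where $\iota$ is complex conjugation
on each summand $\C$.
\end{definition}

\begin{theorem}[Manolescu \cite{Man03}, Khandhawit \cite{Kh}]\label{BF}
Let $W$ be negative definite, with $b_1(W)=0$ and $\partial W=Y$, and let $\s$
be a spin$^c$ structure on $W$. For large $\nu$, finite dimensional
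approximation of the Seiberg--Witten map gives a local map $f_\s$ of weight
$$m=2t+n+\tfrac18\big(c_1(\s)^2+b_2(W)\big),$$
which is well defined up to stable equivalence.
\end{theorem}

The case $b_2(W)=0$ is included. Charge conjugation carries the equations for
$\s$ to those for $\bar\s$ and restricts to $j$ on $V$. So we may take
$f_{\bar\s}=\overline{f_\s}$.

We need the form of the construction for a manifold $Z$ whose boundary is a
disjoint union of homology spheres \cite{Kh}. Choose a metric and a base
connection which are products near the boundary. The \textbf{double Coulomb
slice} $\mathcal C$ consists of the pairs $(\alpha,\phi)$ of an imaginary
$1$-form and a positive spinor such that $d^*\alpha=0$, the restriction of
$\alpha$ to $\partial Z$ is coclosed, and $*\alpha$ has integral zero on each
boundary component. Restriction to the boundary is a linear map
$r\colon\mathcal C\to V(\partial Z)$.

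The Seiberg--Witten map takes $\mathcal C$ to
$\mathcal U=i\Omega^+\oplus\Gamma(S^-)$. Let $\mathcal D$ be the sum of its
linear part and the projection of $r$ to $V^0_{-\infty}(\partial Z)$. After
Sobolev completion $\mathcal D$ is Fredholm. On spinors its index is that of
the Dirac operator. On forms its kernel and cokernel have dimensions $b_1(Z)$
and $b^+(Z)$. If $b_1(Z)>0$ we replace the space of forms by the orthogonal
complement of this kernel. This amounts to working over one point of the Picard
torus.

For a large finite dimensional $U\subset\mathcal U$ put
$U'=\mathcal D^{-1}(U\oplus V^0_{-\nu}(\partial Z))$. The Seiberg--Witten map
and $r$, projected to $U$ and to $V^\nu_{-\nu}(\partial Z)$, induce a map
\begin{equation}\label{approx}
(U')^+\longrightarrow U^+\wedge N/N_0 .
\end{equation}
Here $(N,N_0)$ is an index pair for the approximate flow. It is chosen so that
$N$ contains the boundary values of the approximate solutions in a large ball
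of $U'$, and $N_0$ contains those of the approximate solutions on the boundary
of the ball.

\subsection{The map associated to a double cover}

From now on $W$ is as in Theorem \ref{BF}. A class $\chi\in H^1(W)$ determines
a real line bundle, which we trivialize over $Y$. Write $\s\chi$ for the
spin$^c$ structure obtained by tensoring $\s$ with this bundle. The maps $f_\s$
and $f_{\s\chi}$ have the same weight. If $\chi\ne0$, let $W_\chi$ be the
corresponding connected double cover. Its boundary is $Y\sqcup Y$.

\begin{lemma}\label{bplus}
We have $b^+(W_\chi)=1+b_1(W_\chi)$.
\end{lemma}

\begin{proof}
By duality $b_3(W)=0$ and $b_3(W_\chi)=b_1(W_\chi)+1$. Comparing Euler
characteristics gives $b_2(W_\chi)=2b_2(W)+2+2b_1(W_\chi)$. Close up $W$ by any
manifold with boundary $-Y$. The cover extends trivially over this manifold,
so the multiplicativity and additivity of the signature give
$\sigma(W_\chi)=2\sigma(W)=-2b_2(W)$.
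\end{proof}

Let $\Gamma=T\times\langle\tau\rangle$, where $\tau^2=1$, and let $L$ be the
real sign representation of $\langle\tau\rangle$. For a pointed $T$-space $J$,
let $T$ act diagonally on $J\wedge J$ and let $\tau$ exchange the factors. The
fixed sets of $\tau$ and of $-\tau$ are the images of
$$\Delta(z)=(z,z),\qquad\Delta'(z)=(z,(-1)\cdot z).$$

\begin{definition}\label{model}
Let $R=\R^{s'}\oplus\C^{m'}$ and let $f,f'\colon R^+\to J$ be pointed $T$-maps.
Put
$$\wt R=\R^{s'}\oplus L^{s'-b}\oplus\C^{m'}\oplus(\C\otimes L)^{m'},$$
so that $\wt R^{\tau}$ and $\wt R^{-\tau}$ are both copies of $R$. A
\textbf{covering model of defect $b$} for $(f,f')$ is a pointed $\Gamma$-map
$\wt f\colon\wt R^+\to J\wedge J$ which restricts to $\Delta f$ on the fixed
set of $\tau$ and to $\Delta'f'$ on the fixed set of $-\tau$.
\end{definition}

The following description of fixed points is the relative form of the one given
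by Szymik \cite{Szymik} for closed $4$-manifolds. Lidman and Manolescu
\cite{LM} use the corresponding statement in dimension three.

\begin{proposition}\label{cover}
Let $\chi\ne0$ and let $\nu$ be large. Then $f_\s$ and $f_{\s\chi}$ have
representatives, with a common target $J=E^+\wedge I$, which admit a covering
model of defect $b^+(W_\chi)$.
\end{proposition}

\begin{proof}
Pull back the metric, the spin$^c$ structure $\s$ and the base connection to
$Z=W_\chi$. The deck transformation acts on forms and spinors as an involution
$\tau$ which commutes with $T$. All the spaces and maps of Section \ref{BFsec}
are then $\Gamma$-equivariant. On $V(\partial Z)=V\oplus V$ the involution
exchanges the summands, and the approximate flow is the product flow.

Choose $U$ and $(N,N_0)$ to be $\Gamma$-invariant. This is possible by the
equivariant Conley theory for compact Lie groups on which the construction
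already rests \cite{Floer,Kh}. The flow gives a $\Gamma$-homotopy equivalence
from $N/N_0$ to the quotient $I\wedge I$ of the product index pair. So
\eqref{approx} becomes a $\Gamma$-map
$$(U')^+\longrightarrow U^+\wedge I\wedge I .$$

A configuration is fixed by $\tau$ exactly when it is pulled back from
$(W,\s)$. It is fixed by $-\tau$ exactly when its form is invariant and its
spinor is anti-invariant, that is, when it is pulled back from $(W,\s\chi)$.
In both cases the slice conditions and the equations on $Z$ reduce to those on
$W$. The boundary values lie in the images of $\Delta$ and $\Delta'$
respectively. The fixed sets of $(N,N_0)$ are index pairs for the flow on
$V^\nu_{-\nu}$, and they contain the boundary values required in Section
\ref{BFsec}. The two fixed point maps are therefore finite dimensional
approximations for $(W,\s)$ and $(W,\s\chi)$. They represent $f_\s$ and
$f_{\s\chi}$.

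On forms $\mathcal D$ has index $-b$, where $b=b^+(W_\chi)$. On invariant forms
it has index $0$, because $b_1(W)=b^+(W)=0$. On invariant and anti-invariant
spinors it is the Dirac operator of $\s$ and of $\s\chi$, and both have complex
index $m-2t$. Hence, as virtual representations of $\Gamma$,
$$U'-U=s\R+(s-b)L+m\C+m(\C\otimes L).$$
Finally $U$ is a summand of $E\oplus(E\otimes L)\cong E\oplus E$ for some
$E=\R^a\oplus\C^c$. Suspending by a complement gives a covering model with
$s'=s+a$ and $m'=m+c$.
\end{proof}

Only finitely many spin$^c$ structures and covers occur in each argument below,
and we fix one value of $\nu$ which is large enough for all of them.

\section{Cup products and Seiberg--Witten numbers}

\subsection{The first Betti number of a double cover}

Squaring $H^1(W)\to H^2(W)$ is linear. For each $\chi\in H^1(W)$ we therefore
have a subspace
$$K_\chi=\{\,z\in H^1(W) : z^2+z\chi=0\,\}.$$

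\begin{lemma}\label{betti}
If $\chi\ne0$ then $b_1(W_\chi)\le\dim K_\chi-1$.
\end{lemma}

\begin{proof}
Let $\Z_\chi$ be the local system of integers twisted by $\chi$. As $b_1(W)=0$,
the group $H^1(W;\Z_\chi)$ has rank $b_1(W_\chi)$. Its torsion subgroup is
$\operatorname{Ext}(H_0(W;\Z_\chi),\Z)=\Z_2$. So its image under reduction
modulo $2$ is a subspace of $H^1(W)$ of dimension $b_1(W_\chi)+1$.

A class in $H^1(W;\Z_\chi)$ is represented by a crossed homomorphism. Together
with $\chi$, this defines a homomorphism from $\pi_1(W)$ to
$\Z\rtimes\Z_2=\Z_2*\Z_2$. If $z$ is the reduction of the class, then $z$ and
$z+\chi$ are pulled back from the projections to the two free factors. These
projections have product zero in $H^2(B\Z_2\vee B\Z_2)$. Thus $z\in K_\chi$.
\end{proof}

The next lemma supplies enough classes for which $K_\chi$ is small. Its proof
sums a polynomial over all points of $\F^r$, as in the theorem of Chevalley and
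Warning.

\begin{lemma}\label{span}
Let $H$ and $H'$ be finite dimensional $\F$-vector spaces. Let
$H\times H\to H'$ be a symmetric bilinear product such that $z\mapsto z^2$ is
injective. Call $\chi\in H\setminus\{0\}$ \emph{indecomposable} if the only
solutions of $z^2+z\chi=0$ in $H$ are $0$ and $\chi$. Then the indecomposable
elements span $H$.
\end{lemma}

\begin{proof}
It suffices to find an indecomposable element outside any given hyperplane
$H_0\subset H$. Choose a basis $e_1,\dots,e_r$ of $H_0$ and an element
$e_0\notin H_0$. The squares $e_1^2,\dots,e_r^2$ are linearly independent, so
there is a linear map $\rho\colon H'\to\F^r$ taking them to the standard basis.
Consider the polynomial
$$M(t_1,\dots,t_r)=\det\Big(\rho(e_i^2+e_ie_0)+\sum_{l=1}^r t_l\,\rho(e_ie_l)
\Big)_{i=1,\dots,r},$$
where the displayed vectors are the columns. It has degree at most $r$. The sum
of a monomial over $\F^r$ is zero unless every variable occurs in it. So the
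sum of all the values of $M$ is the coefficient of $t_1\cdots t_r$, which is
$$\sum_{\pi\in S_r}\det\big(\rho(e_1e_{\pi(1)}),\dots,\rho(e_re_{\pi(r)})\big).$$
Since the product is symmetric, $\pi$ and $\pi^{-1}$ give the same columns up
to order. Their terms cancel unless $\pi$ is an involution. A nontrivial
involution gives two equal columns, and the identity contributes $1$.

Hence $M(t)=1$ for some $t\in\F^r$. Put $\chi=e_0+\sum t_le_l$. The linear map
$z\mapsto z^2+z\chi$ is injective on $H_0$, so its kernel is $\{0,\chi\}$.
\end{proof}

\begin{proposition}\label{path}
Every $\chi\in H^1(W)$ with $\chi^2\ne0$ is a sum $\chi_1+\dots+\chi_l$ of
nonzero classes such that $b_1(W_{\chi_i})\le h(W)$ for all $i$.
\end{proposition}

\begin{proof}
The kernel of squaring consists of the homomorphisms $H_1(W;\Z)\to\Z_2$ which
lift to $\Z_4$. It has dimension $h(W)$. Choose a complement $H$ to this kernel
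which contains $\chi$. By Lemma \ref{span}, $\chi$ is a sum of elements
$\chi_i$ which are indecomposable in $H$. Then $K_{\chi_i}\cap H$ is a line, so
$\dim K_{\chi_i}\le h(W)+1$. Now apply Lemma \ref{betti}.
\end{proof}

\subsection{Seiberg--Witten numbers}

We write $\delta$ for the coboundary of a pair. We also write $\theta$ for the
generator of lowest degree in the reduced $T$-equivariant cohomology of a
$T$-fixed sphere. For $R=\R^s\oplus\C^m$, restriction from $R^+$ to $(R^T)^+$
is injective with image generated by $x^m\theta$. Thus $H^*_T(R^+,(R^T)^+)$ has
the basis
$$\delta(x^k\theta),\qquad 0\le k<m,$$
and $\delta(x^k\theta)$ has degree $s+2k+1$.

Let $\xi\in H^*_T(I,I^T)$ and $E=\R^a\oplus\C^c$. Multiplying by the Thom class
of $E$ and restricting gives a class
$\xi_E\in H^*_T(E^+\wedge I,(E^+\wedge I)^T)$. By the naturality of $\delta$,
\begin{equation}\label{susp}
\big(\delta(x^k\theta)\big)_E=\delta(x^{k+c}\theta),
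\end{equation}
and the same formula holds with $R^+$ in place of $I$.

\begin{definition}\label{numbers}
Let $f$ be a local map of weight $m$ and let $\xi\in H_T^{s+2k+1}(I,I^T)$,
where $0\le k<m$. The \textbf{Seiberg--Witten number} $\sw_f(\xi)\in\F$ is
defined by
$$f^*\xi_E=\sw_f(\xi)\,\delta(x^{k+c}\theta).$$
The \textbf{excess} of $\xi$ is $m-1-k$. We abbreviate $\sw_{f_\s}$ to
$\sw_\s$.
\end{definition}

By \eqref{susp} these numbers depend only on the stable class of $f$. The
excess is the power of $x$ needed to reach the top degree. It plays the role of
half the dimension of the moduli space.

\begin{lemma}\label{rules}
The function $\sw_f$ is linear, and
\begin{itemize}
\item[(i)] $\sw_f(\delta(x^k\theta))=1$;
\item[(ii)] $\sw_{\bar f}(\xi)=\sw_f(j^*\xi)$.
\end{itemize}
Here $j^*$ is induced by the action of $j$ on $I$ together with the inversion
of $T$.
\end{lemma}

\begin{proof}
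Linearity is clear. Part (i) follows from \eqref{susp}, since $f$ is an
equivalence on fixed sets. For (ii), note that $\iota$ preserves the Thom class
of $E$ and the class $\delta(x^{k+c}\theta)$ on the source, each being the only
nonzero class in its degree.
\end{proof}

\subsection{The external Steenrod square}\label{Psec}

Let $u$ be the Euler class of $L$, so that $H^*(B\Gamma)=\F[x,u]$. The Euler
class of $\C\otimes L$ is
$$y=x+u^2 .$$

A class $\xi\in H^d(B,B_0)$ has an external square
$P\xi\in H^{2d}_{\langle\tau\rangle}\big((B,B_0)\times(B,B_0)\big)$. It is
natural in the pair, and its restriction to the diagonal is
$\sum_iu^{d-i}Sq^i\xi$. See Steenrod and Epstein \cite[Chapter VII]{SE}.

Apply this to the Borel construction of $(J,J^T)$, for a finite pointed $T$-CW
complex $J$. A class $\xi\in H^d_T(J,J^T)$ gives a class on
$(J,J^T)\times(J,J^T)$ which is equivariant for
$(T\times T)\rtimes\langle\tau\rangle$. Restricting the group and the pair, we
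obtain
$$P\xi\in H^{2d}_\Gamma(J\wedge J,J^T\wedge J^T),\qquad
\Delta^*P\xi=\sum_iu^{d-i}Sq^i\xi .$$

The element $\kappa=(1,-1)\in T\times T$ normalizes $\Gamma$. It commutes with
$T$ and conjugates $\tau$ to $-\tau$. So it fixes $u$ and exchanges $x$ and
$y$. Also $\kappa\Delta=\Delta'$. Since $P\xi$ is restricted from a group which
contains $\kappa$, we have $\kappa^*P\xi=P\xi$.

\section{The invariant $\beta$ of the boundary of a rational ball}

\subsection{Comparing twisted and untwisted Seiberg--Witten numbers}

We first make the comparison for a covering model, where it reduces to a
calculation with polynomials.

\begin{proposition}\label{compare}
Let $R=\R^s\oplus\C^m$. Suppose that $f,f'\colon R^+\to J$ have a covering
model of defect $b\ge0$, and put $e=\lfloor(b+1)/2\rfloor$. If $k\ge0$ and
$k+e<m$, then $f^*\xi=f'^*\xi$ for every $\xi\in H_T^{s+2k+1}(J,J^T)$.
\end{proposition}

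\begin{proof}
Put $d=s+2k+1$ and write $f^*\xi=\epsilon\,\delta(x^k\theta)$ and
$f'^*\xi=\epsilon'\delta(x^k\theta)$. Let $\wt\theta$ be the Thom class of
$\wt R^T=\R^s\oplus L^{s-b}$. The complement of $\wt R^T$ in $\wt R$ has Euler
class $x^my^m$, which is not a zero divisor. So
$\Theta\mapsto\delta(\Theta\wt\theta)$ is an isomorphism
$$\F[x,u]/(x^my^m)\cong H^*_\Gamma\big(\wt R^+,(\wt R^T)^+\big).$$
Choose a polynomial $\Theta$ with $\wt f^*P\xi=\delta(\Theta\wt\theta)$.

Restrict this equation to the fixed set of $\tau$, whose relative
$\Gamma$-equivariant cohomology is $\F[x,u]/(x^m)$. The class $\wt\theta$
restricts to $u^{s-b}\theta$, and $\wt f$ restricts to $\Delta f$. The Steenrod
squares commute with $\delta$, and the total square satisfies
$Sq\,\theta=\theta$ and $Sq\,x=x+x^2$. Therefore
$$u^{s-b}\,\Theta\equiv\epsilon\sum_iu^{d-i}Sq^i(x^k)
=\epsilon\,u^{d-2k}(xu^2+x^2)^k=\epsilon\,u^{s+1}x^ky^k\pmod{x^m}.$$
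As $u$ is not a zero divisor modulo $x^m$, we obtain
\begin{equation}\label{first}
\Theta\equiv\epsilon\,u^{b+1}x^ky^k\pmod{x^m}.
\end{equation}

Let $\omega\colon\wt R\to\wt R$ exchange the two complex summands. Then
$\kappa\wt f\omega$ is a covering model for $(f',f)$. Since
$\kappa^*P\xi=P\xi$, its polynomial is obtained from $\Theta$ by exchanging $x$
and $y$. Applying \eqref{first} to this model gives
\begin{equation}\label{second}
\Theta\equiv\epsilon'\,u^{b+1}x^ky^k\pmod{y^m}.
\end{equation}

The ring $\F[x,u]$ is a free $\F[x,y]$-module on $1$ and $u$, with $u^2=x+y$.
Write $b+1=2e+i$ with $i\in\{0,1\}$, so that
$$u^{b+1}x^ky^k=u^i(x+y)^ex^ky^k .$$
Consider the coefficient of $u^ix^{k+e}y^k$ in $\Theta$. Since $k+e<m$, it
equals $\epsilon$ by \eqref{first}. Since $k<m$, it equals $\epsilon'$ by
\eqref{second}.
\end{proof}

The geometric statement is as follows.

\begin{theorem}\label{twist}
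Let $W$ be a negative definite $4$-manifold with $b_1(W)=0$, bounded by an
integral homology sphere. Let $\s$ be a spin$^c$ structure on $W$, and let
$\chi\in H^1(W)$ satisfy $\chi^2\ne0$. Then
$$\sw_{\s\chi}(\xi)=\sw_\s(\xi)$$
for every class $\xi$ of excess at least $1+\lfloor h(W)/2\rfloor$. If
$H_1(W;\Z)$ has no element of order $4$, the equality holds for every
$\chi\in H^1(W)$ and every $\xi$ of positive excess.
\end{theorem}

\begin{proof}
Write $\chi=\chi_1+\dots+\chi_l$ as in Proposition \ref{path}. Put $\s_0=\s$
and $\s_i=\s_{i-1}\chi_i$. All the maps $f_{\s_i}$ have the same weight. By
Proposition \ref{cover} and Lemma \ref{bplus}, representatives of
$f_{\s_{i-1}}$ and $f_{\s_i}$ admit a covering model of defect
$b\le1+h(W)$. For this defect
$\lfloor(b+1)/2\rfloor\le1+\lfloor h(W)/2\rfloor$.

Passing from $\xi$ to $\xi_E$ adds $c$ to both $k$ and $m$, so it preserves the
excess. Proposition \ref{compare} applied to $\xi_E$ therefore gives
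$\sw_{\s_{i-1}}(\xi)=\sw_{\s_i}(\xi)$ for each $i$. For the last assertion,
note that if $h(W)=0$ then every nonzero $\chi$ has $\chi^2\ne0$.
\end{proof}

\subsection{The bound on $\beta$}

\begin{theorem}\label{main}
Let $W$ be a smooth negative definite $4$-manifold with $b_1(W)=0$, bounded by
an integral homology sphere $Y$. If $w_2(W)$ is the square of a class in
$H^1(W;\Z_2)$, then
$$\beta(Y)\ \ge\ \tfrac18\, b_2(W)-1-\lfloor h(W)/2\rfloor .$$
In particular, if $W$ is a rational homology ball and $H_1(W;\Z)$ has no
element of order $4$, then $\beta(Y)\in\{-1,0,1\}$.
\end{theorem}

\subsubsection{Two lemmas for Theorem \ref{main}}

\begin{lemma}\label{square}
If $W$ has even intersection form and $H_1(W;\Z)$ has no element of order $4$,
then $w_2(W)=\chi^2$ for some $\chi\in H^1(W)$.
\end{lemma}

\begin{proof}
The class $w_2(W)$ vanishes on $H_2(W;\Z)$, so it lies in
$\operatorname{Ext}(H_1(W;\Z),\Z_2)$; compare Bohr \cite[Lemma 1]{Bohr}. It is
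therefore the reduction of a $2$-primary torsion class in $H^2(W;\Z)$. By
hypothesis this class has order at most $2$, so it is the integral Bockstein of
some $\chi$. Its reduction is $Sq^1\chi=\chi^2$.
\end{proof}

The second lemma produces a class which distinguishes a local map from its
conjugate.

\begin{lemma}\label{test}
Let $I$ be a space of type SWF at level $s$, and let $p=p(I)$. There is a class
$\xi\in H_T^{s+4p+1}(I,I^T)$ such that $\xi+j^*\xi=\delta(x^{2p}\theta)$.
\end{lemma}

\begin{proof}
Use $EG$ as a model for $ET$. The Borel construction for $T$ is then a double
cover of that for $G$, and $j^*$ is induced by the deck transformation. On
reduced singular cochains there is a natural exact sequence
$$0\longrightarrow C^*_G\xrightarrow{\ \pi\ }C^*_T\xrightarrow{\ \tr\ }C^*_G
\longrightarrow0,\qquad\pi\tr=1+j^*,$$
whose connecting homomorphism is multiplication by $q$.

Let $z\in C^*_G(I^T)$ be a cocycle representing $v^p\theta$, and choose
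$\eta_0\in C^*_T(I^T)$ with $\tr\eta_0=z$. Then $d\eta_0=\pi\zeta_0$ for a
cocycle $\zeta_0$ representing $qv^p\theta$. By the definition of $p$, the
cocycle $\zeta_0$ extends to a cocycle $\zeta\in C^*_G(I)$. Extend $\eta_0$ to
a cochain $\eta\in C^*_T(I)$.

The cocycle $\pi\zeta+d\eta$ vanishes on $I^T$. Let $\xi$ be its relative
class. We have
$$(1+j^*)(\pi\zeta+d\eta)=d(\pi\tr\eta).$$
The cochain $\pi\tr\eta$ extends the cocycle $\pi z$, which represents
$x^{2p}\theta$. So the right hand side represents $\delta(x^{2p}\theta)$.
\end{proof}

\subsubsection{Proof of Theorem \ref{main}}

Let $w_2(W)=\chi^2$, where we take $\chi=0$ if $W$ is spin. The
complexification of the real line bundle of $\chi$ has torsion first Chern
class, which reduces to $\chi^2$. It is therefore the determinant line of a
spin$^c$ structure $\s$, and
$$c_1(\s)^2=0,\qquad\bar\s=\s\chi .$$
The weight of $f_\s$ is $m=2t+n+\frac18b_2(W)$. By Definition \ref{beta},
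$$\beta(Y)-\tfrac18b_2(W)=2p-m,\qquad p=p(I).$$

Put $e=1+\lfloor h(W)/2\rfloor$ and suppose that $2p-m<-e$. Then the class
$\xi$ of Lemma \ref{test} has excess $m-1-2p\ge e$. So
$\sw_{\bar\s}(\xi)=\sw_\s(\xi)$: this is trivial if $\chi=0$, and follows from
Theorem \ref{twist} otherwise. On the other hand Lemma \ref{rules} gives
$$\sw_\s(\xi)+\sw_{\bar\s}(\xi)=\sw_\s(\xi+j^*\xi)
=\sw_\s\big(\delta(x^{2p}\theta)\big)=1 .$$
This contradiction proves the inequality.

Now let $W$ be a rational ball with $h(W)=0$. By Lemma \ref{square} the
inequality applies to both $W$ and $-W$. It gives $\beta(Y)\ge-1$ and
$-\beta(Y)=\beta(-Y)\ge-1$. \qed

\begin{example}\label{sharp}
The bound is attained by the example of Fintushel and Stern, which we describe
following Kawauchi \cite{Kawauchi}. The mapping torus of
$\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ is a non-orientable
torus bundle with first homology $\Z$. Its orientation cover is $0$-surgery on
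the figure eight knot, and a meridian of the knot maps to twice a generator.
Take the mapping cylinder of this cover and attach a $2$-handle along the
meridian with framing $\pm1$. The result is a rational ball with first homology
$\Z_2$. Its boundary is $\Sigma(2,3,7)$, with one of its two orientations, and
$\beta(\Sigma(2,3,7))=-1$ by \cite{Man16}.
\end{example}

\subsection{Seifert homology spheres and rationally slice knots}

Orient a Seifert homology sphere as the boundary of its negative definite
plumbing. Let $\alpha$ and $\gamma$ be the two companions of $\beta$ defined in
\cite{Man16}. They satisfy $\alpha(-Y)=-\gamma(Y)$.

\begin{theorem}[Stoffregen \cite{StSeifert,StSums}]\label{stoff}
\leavevmode
\begin{itemize}
\item[(i)] A Seifert homology sphere $Y$ has $\beta(Y)=\gamma(Y)=-\bar\mu(Y)$.
\item[(ii)] Any two integral homology spheres satisfy
$$\gamma(Y)+\beta(Y')\le\beta(Y\# Y')\le\alpha(Y)+\beta(Y').$$
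\end{itemize}
\end{theorem}

\begin{corollary}\label{seifert}
Let $Y_0$ and $Y_1$ be Seifert homology spheres joined by a rational homology
cobordism whose first homology has no element of order $4$. Then
$|\bar\mu(Y_0)-\bar\mu(Y_1)|\le1$. In particular, if a Seifert homology sphere
$Y$ bounds a rational ball with no element of order $4$ in its first homology,
then $|\bar\mu(Y)|\le1$.
\end{corollary}

\begin{proof}
Removing a neighbourhood of an arc from the cobordism gives a rational ball
with the same first homology and with boundary $Y_1\#-Y_0$. By Theorem
\ref{stoff}(ii),
$$\gamma(Y_1)-\beta(Y_0)\le\beta(Y_1\#-Y_0)\le\beta(Y_1)-\gamma(Y_0).$$
By (i) both bounds equal $\bar\mu(Y_0)-\bar\mu(Y_1)$. Now apply Theorem
\ref{main}.
\end{proof}

\begin{example}
The plumbing for $\Sigma(2,4k-1,8k-1)$ has central weight $-1$ and three legs
$$(-2),\qquad(-3,-2,\dots,-2),\qquad(1-8k),$$
the second of length $2k-1$. Its signature is $-2k-2$. Its Wu class is the sum
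of the vertices of the first and third legs and the odd-numbered vertices of
the second, and has square $-10k-2$. So $\bar\mu=k$. The plumbing lattice is
diagonalizable, so Donaldson's theorem does not prevent these spheres from
bounding rational balls. Corollary \ref{seifert} shows that for $k\ge2$ any
such ball has an element of order $4$ in its first homology.
\end{example}

\begin{corollary}
Suppose that a knot $K\subset S^3$ bounds a smooth disc in a rational ball
whose first homology has no element of order $4$. Then
$|\beta(S^3_{1/r}(K))|\le1$ for every integer $r$.
\end{corollary}

\begin{proof}
The ball is obtained from the exterior of the disc by attaching a $2$-handle
along a meridian. Changing the framing of this handle by $-r$ gives a manifold
with boundary $S^3_{1/r}(K)$. It has the same fundamental group and Euler
characteristic as the ball, so it is a rational ball to which Theorem
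\ref{main} applies.
\end{proof}

\subsection{Relation to bounds obtained from a spin cover}

For a closed $4$-manifold $X$ with even intersection form and nonzero
signature, Bohr \cite[Theorem 3]{Bohr} applies Furuta's theorem to a spin cover
and obtains
$$\tfrac54|\sigma(X)|\le b_2(X)+2l-2,$$
where $l$ is the number of cyclic summands in the $2$-primary torsion of
$H_1(X;\Z)$. The same dependence on $l$ appears for rational balls. If $W$ is
the boundary connected sum of $l$ copies of the ball in Example \ref{sharp},
then its spin double cover has $b_1=l-1$, and hence $b^+=l$. By contrast, when
$h(W)=0$ each of the covers used in Theorem \ref{twist} has $b^+=1$.

The hypotheses on torsion enter our argument twice. Lemma \ref{span} requires
squaring to be injective, which accounts for the term $h(W)$. Moreover a double
cover only compares spin$^c$ structures which differ by an element of order
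two, which accounts for the condition on $w_2(W)$. The calculation in
Proposition \ref{compare} does not extend to cyclic covers of degree four,
because the generator of $H^1(B\Z_4)$ has square zero. Whether
$|\beta(Y)|\le1$ for the boundary of every rational homology ball is not
decided here.

\section*{Appendix}

The following table lists the main notation.

\begin{center}
\begin{tabular}{ll}
\textbf{Homotopy theory} & \\ \hline
$T$, $G$, $\Gamma$ & $S^1$, $\mathrm{Pin}(2)$ and $T\times\langle\tau\rangle$\\
$u$, $x$, $y$ & Euler classes of $L$, $\C$ and $\C\otimes L$
  (Section \ref{Psec})\\
$I$ & space of type SWF at level $s$ (Definition \ref{swf})\\
$p(I)$ & least $p$ such that $qv^p\theta$ extends over $I$\\
$\wt f$ & covering model (Definition \ref{model})\\
$\sw_f(\xi)$ & Seiberg--Witten number (Definition \ref{numbers})\\
$P\xi$ & external Steenrod square (Section \ref{Psec})\\[1ex]
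\textbf{Manifolds} & \\ \hline
$W_\chi$ & double cover of $W$ defined by $\chi\in H^1(W)$\\
$\s\chi$ & twist of $\s$ by the real line bundle of $\chi$\\
$f_\s$ & relative Bauer--Furuta map (Theorem \ref{BF})\\
$h(W)$ & number of summands $\Z_{2^r}$ with $r\ge2$ in $H_1(W;\Z)$
\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{AL} S. Akbulut and K. Larson, \emph{Brieskorn spheres bounding
rational balls}, Proc. Amer. Math. Soc. 146 (2018).

\bibitem{Baraglia} D. Baraglia, \emph{Equivariant Seiberg--Witten theory},
arXiv:2406.00642.

\bibitem{Bohr} C. Bohr, \emph{On the signatures of even $4$-manifolds}, Math.
Proc. Cambridge Philos. Soc. 132 (2002); arXiv:math/0002151.

\bibitem{FS} R. Fintushel and R. Stern, \emph{A $\mu$-invariant one homology
$3$-sphere that bounds an orientable rational ball}, in: Four-manifold theory,
Contemp. Math. 35, Amer. Math. Soc. (1984).

\bibitem{Floer} A. Floer, \emph{A refinement of the Conley index and an
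application to the stability of hyperbolic invariant sets}, Ergodic Theory
Dynam. Systems 7 (1987).

\bibitem{Kawauchi} A. Kawauchi, \emph{Rational-slice knots via strongly
negative-amphicheiral knots}, Commun. Math. Res. 25 (2009).

\bibitem{Kh} T. Khandhawit, \emph{A new gauge slice for the relative
Bauer--Furuta invariants}, Geom. Topol. 19 (2015).

\bibitem{LL} R. Lee and T.-J. Li, \emph{Intersection forms of non-spin four
manifolds}, Math. Ann. 319 (2001).

\bibitem{LM} T. Lidman and C. Manolescu, \emph{Floer homology and covering
spaces}, Geom. Topol. 22 (2018).

\bibitem{Man03} C. Manolescu, \emph{Seiberg--Witten--Floer stable homotopy type
of three-manifolds with $b_1=0$}, Geom. Topol. 7 (2003).

\bibitem{Man16} C. Manolescu, \emph{Pin(2)-equivariant Seiberg--Witten Floer
homology and the triangulation conjecture}, J. Amer. Math. Soc. 29 (2016).

\bibitem{Nakamura} N. Nakamura, \emph{Mod $p$ equality theorem for
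Seiberg--Witten invariants under $\Z_p$-actions}, arXiv:0905.3022.

\bibitem{Neumann} W. Neumann, \emph{An invariant of plumbed homology spheres},
in: Topology Symposium, Siegen 1979, Lecture Notes in Math. 788, Springer
(1980).

\bibitem{RW} Y. Ruan and S. Wang, \emph{Seiberg--Witten invariants and double
covers of $4$-manifolds}, Comm. Anal. Geom. 8 (2000).

\bibitem{SE} N. Steenrod and D. Epstein, \emph{Cohomology operations}, Ann. of
Math. Studies 50, Princeton Univ. Press (1962).

\bibitem{StSums} M. Stoffregen, \emph{Manolescu invariants of connected sums},
Proc. Lond. Math. Soc. 115 (2017).

\bibitem{StSeifert} M. Stoffregen, \emph{Pin(2)-equivariant Seiberg--Witten
Floer homology of Seifert fibrations}, Compos. Math. 156 (2020).

\bibitem{Szymik} M. Szymik, \emph{Bauer--Furuta invariants and Galois
symmetries}, Q. J. Math. 63 (2012).

\end{thebibliography}

\end{document}
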